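\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\Ent}{\mathcal{E}}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\per}{per}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\title{\textbf{The maximal Gaussian perimeter of high-dimensional convex sets}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma_n$ be the largest Gaussian perimeter of a convex set in $\R^n$. We prove that $\Gamma_n/n^{1/4}$ converges to an explicit constant $c_*\approx0.3126$, and that intersections of random halfspaces are asymptotically extremal. For intersections of $N$ halfspaces, the optimal dimension-free bound is shown to be $(1/e+o(1))\sqrt{2\log N}$.
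\end{abstract}

\tableofcontents

\section{Introduction and main results}

Random polytopes supply many of the extremal examples of high-dimensional convexity, but usually they are known to be extremal only up to a constant factor. A prominent instance is the reverse isoperimetric problem in Gauss space. Let $\varphi_n$ be the standard Gaussian density on $\R^n$, and put
\[
\per(K):=\int_{\partial K}\varphi_n,\qquad \Gamma_n:=\sup_K\per(K),
\]
where the integral is with respect to surface area and $K$ ranges over the closed convex sets with non-empty interior. The number $\Gamma_n$ governs the dependence on the dimension in multivariate Berry--Esseen bounds \cite{Bentkus,Raic} and in algorithms for learning convex sets \cite{KOS}.

Ball \cite{Ball} proved that $\Gamma_n\le4n^{1/4}$. Nazarov \cite{Naz} showed, by intersecting random halfspaces, that this order is correct, and obtained
\[
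0.28<\liminf_{n\to\infty}\frac{\Gamma_n}{n^{1/4}}\le\limsup_{n\to\infty}\frac{\Gamma_n}{n^{1/4}}<0.64.
\]
Rai\v{c} \cite{Raic} lowered the upper constant to $0.59$. The lower constant was rederived by Nadimpalli and Pascale \cite{NP}, and was recently raised to about $0.3126$ by Ivanisvili and Xie \cite{IX}, who refined Nazarov's analysis. To our knowledge, even the existence of the limit has remained open.

The random model in question is
\[
H_{N,n}:=\{x\in\R^n:\langle x,U_i\rangle\le h\text{ for }i=1,\ldots,N\},
\]
where $h>0$ and $U_1,\ldots,U_N$ are independent and uniform on the unit sphere. Building on Dyer, F\"uredi and McDiarmid \cite{DFM}, thresholds for the measure of such intersections were found by Pivovarov \cite{Piv} and by Bonnet, Chasapis, Grote, Temesvari and Turchi \cite{BCGTT}. As in \cite{BCGTT}, one can compute the probability that a point survives all the cuts from the tail of a beta marginal, and read it only on the thin shell that carries the measure. We do this inside the critical window. There, on the sphere of radius $\sqrt n+s/\sqrt2$, the survival probability tends to $\exp(-e^{m+as})$ for some parameters $a$ and $m$. Accordingly, with $\xi$ a standard normal variable, we define
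\[
g(y):=\exp(y-e^y),\qquad J_*:=\sup_{a>0,\ m\in\R}\sqrt a\;\E\,g(m+a\xi),\qquad c_*:=2^{1/4}J_*.
\]

\begin{theorem}[Maximal Gaussian perimeter]\label{thm:main}
We have
\[
\lim_{n\to\infty}\frac{\Gamma_n}{n^{1/4}}=c_*.
\]
\end{theorem}

Numerical evaluation gives $c_*\approx0.3126$, attained near $a=1.06$ and $m=-0.26$; these values play no role in the proofs. Thus Nazarov's construction, with optimized parameters, is asymptotically the best possible. The new part of Theorem \ref{thm:main} is the upper bound.

Next, let $\Gamma_{N,n}$ be the supremum of $\per(K)$ over intersections of at most $N$ halfspaces in $\R^n$. Another result of Nazarov, recorded in \cite{KOS}, is that $\Gamma_{N,n}\le\sqrt{2\log N}+2$. We determine the optimal leading constant here as well. As usual, $a\ll b$ means $a/b\to0$ and $a\sim b$ means $a/b\to1$.

\begin{theorem}[Threshold for the number of facets]\label{thm:facets}\leavevmode
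\begin{enumerate}[label={\emph{(\alph*)}}]
\item As $N\to\infty$, we have $\sup_n\Gamma_{N,n}\sim e^{-1}\sqrt{2\log N}$.
\item Let $N=N(n)\to\infty$. Then, as $n\to\infty$,
\[
\Gamma_{N,n}\sim\begin{cases}e^{-1}\sqrt{2\log N}&\text{ if }\log N\ll\sqrt n,\\ c_*n^{1/4}&\text{ if }\log N\gg\sqrt n.\end{cases}
\]
\end{enumerate}
\end{theorem}

Part (a) yields the asymptotically sharp form of the anti-concentration bound known in statistics as Nazarov's inequality \cite{CCK}.

\begin{corollary}\label{cor:max}
The maximum of $N$ jointly Gaussian variables, with arbitrary means and with variances at least $1$, has a density bounded by $(e^{-1}+o(1))\sqrt{2\log N}$, where $o(1)$ depends only on $N$. Independent standard normal variables attain this bound.
\end{corollary}

The upper bounds express that no polyhedron has a steeper survival profile than a random one. Their core is Proposition \ref{prop:entropy}, which improves one of Nazarov's estimates from $1-p$ to $p\log(1/p)$, where $p$ is the measure of the polyhedron on a given sphere. It was suggested by its Boolean counterparts, the coding lemma of Paturi, Pudl\'ak and Zane \cite{PPZ} and Traxler's influence bound \cite{Traxler}. We prove it through the Brownian representation of entropy (see \cite{Lehec}), after showing that normals at nearby points rarely form an obtuse angle. That step is inspired by Talagrand's positivity principle \cite{Tal}, and uses the trace of a product of Hessians as in Hu's inequality \cite{Hu}. Log-concavity then reduces Theorem \ref{thm:main} to a one-dimensional problem, which is solved in Section \ref{sec:notation}. The upper bounds are proved in Section \ref{sec:upper} and the lower bounds in Section \ref{sec:random}.

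\section{Notation and auxiliary estimates}\label{sec:notation}

We write $\|\cdot\|$ for the Euclidean norm, $B_2^n$ for its unit ball, $V_n$ for volume, and $\sigma$ for the uniform probability measure on the unit sphere. The standard Gaussian measure is $\gamma_n$, and $G$ has law $\gamma_n$. The density and the distribution function of $\xi$ are $\varphi$ and $\Phi$. We set $x_\pm:=\max\{\pm x,0\}$, and $\Ent(p):=p\log(1/p)$ for $p\in[0,1]$.

The function $\lambda:=\varphi/\Phi$ is positive, decreasing and $1$-Lipschitz, with $\lambda(0)<1$. Since $\lambda=(\log\Phi)'$ and $\Phi(\xi)$ is uniform on $[0,1]$,
\begin{equation}\label{eq:one}
\int_0^\infty\E\lambda(v+\xi)\de v=-\E\log\Phi(\xi)=1.
\end{equation}
Two standard Gaussian vectors $X,X'$ are \emph{$c$-correlated}, $c\in[0,1]$, if they are jointly Gaussian and their cross-covariance is $c$ times the identity. In that case, expansion in Hermite polynomials gives
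\begin{equation}\label{eq:hermite}
\E(\|X\|-\|X'\|)^2\le2(1-c).
\end{equation}

\subsection{Facets of polyhedra}

By a polyhedron we mean a set with non-empty interior of the form
\[
P=\{x\in\R^n:\langle x,u_i\rangle\le h_i\text{ for all }i\},
\]
with finitely many distinct unit vectors $u_i$. We put
\[
P_i:=\{x\in P:\langle x,u_i\rangle=h_i\},\qquad w_i:=\int_{P_i}\varphi_n,
\]
so that $\per(P)=\sum_iw_i$. The derivative of $\int_P\psi$ with respect to $h_i$ is $\int_{P_i}\psi$ for the weights $\psi$ used below. The prisms $P_i+(0,\infty)u_i$ are disjoint, because the point of $P$ nearest to $y+ru_i$ is $y$ whenever $y\in P_i$ and $r>0$. Deleting some of the constraints can only increase the remaining $w_i$.

The boundary measure of a convex body depends weakly continuously on the body \cite[Section 4.2]{Schneider}. Hence $\Gamma_n$ is also the supremum of $\per(P)$ over polyhedra. The following estimates are due to Nazarov \cite{Naz}.

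\begin{lemma}\label{lem:naz}
Every polyhedron satisfies
\[
\text{\emph{(a)}}\quad\sum_i\frac{w_i}{1+(h_i)_+}\le1,\qquad\qquad\text{\emph{(b)}}\quad\sum_ih_iw_i\le\sqrt{2n}.
\]
\end{lemma}

\begin{proof}
The $i$-th prism has Gaussian measure $w_i\int_0^\infty e^{-rh_i-r^2/2}\de r\ge w_i/(1+(h_i)_+)$, which gives (a). By the divergence theorem, the sum in (b) equals $\int_P(n-\|x\|^2)\de\gamma_n$, and $\|G\|^2$ has mean $n$ and variance $2n$.
\end{proof}

\subsection{A one-dimensional extremal problem}

For a non-decreasing, piecewise affine function $s\colon\R\to\R$, let
\[
J(s):=\int_\R g(y)\varphi(s(y))\sqrt{s'(y)}\de y.
\]
For $s(y)=(y-m)/a$ this equals $\sqrt a\,\E g(m+a\xi)$. So $J_*$ is the supremum of $J$ over increasing affine functions. It is finite by the Cauchy--Schwarz inequality.

\begin{lemma}\label{lem:concave}
If $s$ is concave, non-decreasing and piecewise affine with finitely many pieces, then $J(s)\le J_*$.
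\end{lemma}

\begin{proof}
Suppose that $J(s)>J_*$. After adding a small multiple of $y$, we may assume that all slopes of $s$ are positive. Consider
\[
J\bigl(s(\cdot+c_1)+c_2\bigr)=\int g(y-c_1)\varphi(s(y)+c_2)\sqrt{s'(y)}\de y.
\]
As $|c_1|\to\infty$ this is at most $J_*+o(1)$, uniformly in $c_2$, since the probability density $g(\cdot-c_1)$ concentrates on one unbounded piece of $s$. For bounded $c_1$ it tends to $0$ as $|c_2|\to\infty$. Hence it has a maximum, and we may assume that this occurs at $c_1=c_2=0$. With $w:=g\varphi(s)\sqrt{s'}$, differentiation gives
\[
\int w(y)(e^y-1)\de y=\int w(y)s(y)\de y=0.
\]

For $b>0$, the function $bs(y)+1-e^y$ is strictly concave, tends to $-\infty$ at both ends, and integrates to zero against $w$. It therefore has exactly two zeros $y_1<y_2$, which depend continuously on $b$. The slope of the chord of $s$ over $[y_1,y_2]$ stays in a compact subset of $(0,\infty)$, so for some $b$ it equals $b$. Fix this $b$, and let $\ell$ be the affine function that agrees with $s$ at $y_1$ and $y_2$. Put
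\[
\omega:=\frac{g}{\sqrt b\,\varphi(\ell)},\qquad\Psi(x):=\int_{-\infty}^x\varphi^2,\qquad D:=\Psi(s)-\Psi(\ell).
\]
Both $D$ and $(\log\omega)'=b\ell(y)+1-e^y$ are non-negative on $[y_1,y_2]$ and non-positive elsewhere. Thus $\omega'D\ge0$, and for large $Y$,
\[
\int_{-Y}^Y\omega D'\le\omega(Y)D(Y)-\omega(-Y)D(-Y)\le\omega(-Y)\Psi(\ell(-Y))\le\frac{g(-Y)}{\sqrt b}\longrightarrow0,
\]
where we used $\Psi\le\varphi$ on $(-\infty,0]$. On the other hand,
\[
2g\varphi(s)\sqrt{s'}\le\frac{g^2}{\omega}+\omega\varphi(s)^2s'=2g\varphi(\ell)\sqrt b+\omega D'.
\]
Integration yields $J(s)\le J(\ell)\le J_*$, a contradiction.
\end{proof}

Concavity can be dropped if the derivative is replaced by the least slope of a chord to the left.

\begin{lemma}\label{lem:chords}
Let $I$ be a bounded interval, and let $s\colon I\to\R$ and $b\colon I\to[0,\infty)$ be bounded and measurable. Assume that $s(y)-s(y')\ge b(y)(y-y')$ for all $y'<y$ in $I$. Then
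\[
\int_Ig\,\varphi(s)\sqrt b\le J_*.
\]
\end{lemma}

\begin{proof}
Let $|s|\le C$ and let $\eta>0$ be small. By averaging, some translate of $\eta\mathbb Z$ meets $I$ in points $y_0<\dots<y_l$ such that
\[
\int_Ig\,\varphi(s)\sqrt b\le\eta\sum_{k=1}^lg(y_k)\varphi(s(y_k))\sqrt{b(y_k)}+O(\eta).
\]
For $-C\le s_0\le\dots\le s_l\le C$, define
\[
b_k:=\min_{j<k}\frac{s_k-s_j}{y_k-y_j},\qquad\Sigma:=\eta\sum_{k=1}^lg(y_k)\varphi(s_k)\sqrt{b_k}.
\]
The choice $s_k=s(y_k)$ gives $b_k\ge b(y_k)$, so it suffices to bound the maximum of $\Sigma$.

Take a maximizer. Fix $k$, let $j$ be the largest index attaining the minimum in $b_k$, and suppose that $j<k-1$. Then $(y_{k-1},s_{k-1})$ lies strictly below the segment from $(y_j,s_j)$ to $(y_k,s_k)$. In particular $s_j\le s_{k-1}<s_k$. Consider the strictly log-concave function $\psi(x):=\varphi(x)\sqrt{x-s_j}$.

If $\psi'(s_k)<0$, decrease $s_k$ slightly. The index $j$ still attains the minimum, so the $k$-th term of $\Sigma$ increases. No other term decreases.

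If $\psi'(s_k)\ge0$, then $\psi$ is strictly increasing on $[s_j,s_k]$. Raise $s_{k-1}$ until the point lies on the segment. Before the change, the $(k-1)$-th term is at most $\eta g(y_{k-1})\psi(s_{k-1})(y_{k-1}-y_j)^{-1/2}$. After the change it equals this expression at the new value of $s_{k-1}$, since no earlier point lies above the line through the segment. Hence this term increases. The later terms are unchanged, because a line lying above both endpoints lies above the segment.

Both cases contradict maximality. Therefore $b_k=(s_k-s_{k-1})/\eta$ for all $k$. It follows that the sequence $(s_k)$ is concave and that $b_k\le2C/(k\eta)$. Let $\bar s$ be its piecewise affine interpolation, extended affinely to $\R$. On $[y_{k-1},y_k]$, the function $g\varphi(\bar s)$ differs from $g(y_k)\varphi(s_k)$ by $O(\eta+1/k)$. By Lemma \ref{lem:concave},
\[
\Sigma\le J(\bar s)+O\Bigl(\eta\sum_{k=1}^l(\eta+1/k)(k\eta)^{-1/2}\Bigr)\le J_*+O(\sqrt\eta).
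\]
Let $\eta\to0$.
\end{proof}

\section{Perimeters of arbitrary polyhedra}\label{sec:upper}

Given a polyhedron $P$, let $d(x)$ be the distance from $x$ to $P$. This function is convex and $1$-Lipschitz. Outside $P$ its gradient is the outer unit normal pointing from the nearest point of $P$ to $x$. On $P$ we set $\nabla d=0$.

\subsection{Preparatory lemmas}

\begin{lemma}\label{lem:order}
Let $V\colon\R^n\to[0,\infty)$ be convex and $1$-Lipschitz, and let $G,G'$ be $c$-correlated with $c\in[0,1]$. Then
\[
\E\langle\nabla V(G),\nabla V(G')\rangle_-\le\Bigl(e\int V^2\de\gamma_n\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
By convexity and non-negativity,
\[
\langle\nabla V(G),\nabla V(G')\rangle_-\le V\bigl(G'-\nabla V(G)\bigr).
\]
Let $\psi(c)$ be the expectation of the right-hand side. Assume first that $V$ is smooth, with bounded derivatives of all positive orders. Gaussian integration by parts gives $\frac{\mathrm d}{\mathrm dc}\E\,\Theta(G,G')=\E\sum_j\partial_{x_j}\partial_{x_j'}\Theta(G,G')$, which for $\Theta(x,x')=V(x'-\nabla V(x))$ reads
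\[
\psi'(c)=-\E\operatorname{tr}\bigl[\nabla^2V(G'-\nabla V(G))\,\nabla^2V(G)\bigr]\le0.
\]
So $\psi(c)\le\psi(0)$, and this extends to general $V$ by mollification.

For $c=0$ the vectors are independent. If $\|v\|\le1$, the density of $G'-v$ with respect to $\gamma_n$ has second moment $e^{\|v\|^2}\le e$. The Cauchy--Schwarz inequality, applied conditionally on $G$, now bounds $\psi(0)$ as claimed.
\end{proof}

The distance function may be large on a set of large measure, so we apply Lemma \ref{lem:order} locally, at a well-chosen scale.

\begin{lemma}\label{lem:positive}
For every $\eps>0$ there is $\delta>0$ with the following property. For every $n$, every polyhedron in $\R^n$, and all $(1-t)$-correlated $X,X'$ with $0\le t\le\delta^2$,
\[
\E\bigl[\langle\nabla d(X),\nabla d(X')\rangle_-\ind_{\{d(X')\le\delta\}}\bigr]\le4\eps.
\]
\end{lemma}

\begin{proof}
By Gaussian concentration there is $M=M(\eps)$ such that $\int V^4\de\gamma_n\le M$ for every $1$-Lipschitz $V\ge0$ with $\gamma_n(V\le1)\ge\eps$. Choose $L$ with $M/L^2\le\eps^2$ and an integer $k$ with $2L^2/k\le\eps^2$, and put $\delta:=2^{-k}$. Since $\sum_{j=1}^k(2^jx)^2\ind_{\{2^jx\le L\}}\le2L^2$ for all $x\ge0$, some $\tau\in\{2^{-1},\ldots,2^{-k}\}$ satisfies
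\begin{equation}\label{eq:scale}
\E\bigl[(d(X)/\tau)^2\ind_{\{d(X)/\tau\le L\}}\bigr]\le\eps^2.
\end{equation}

As $t\le\tau^2$, we can write $X=W+\tau G$ and $X'=W+\tau G'$, where $G,G'$ are $(1-t/\tau^2)$-correlated and independent of the Gaussian vector $W$. Condition on $W$ and put $V(x):=d(W+\tau x)/\tau$. Then $\nabla V(G)=\nabla d(X)$ and $\nabla V(G')=\nabla d(X')$.

If $\gamma_n(V\le1)<\eps$, the conditional expectation of the variable in the statement is at most $\eps$, because $\delta\le\tau$. Otherwise, Lemma \ref{lem:order} bounds it by
\[
\sqrt e\,\Bigl(\int V^2\ind_{\{V\le L\}}\de\gamma_n+\frac{M}{L^2}\Bigr)^{1/2}.
\]
Averaging over $W$ and using \eqref{eq:scale}, we get the bound $\eps+\sqrt{2e}\,\eps\le4\eps$.
\end{proof}

We come to the main estimate. If $0\in P$, the \emph{survival profile}
\[
\pi(r):=\sigma(\{\theta:r\theta\in P\}),\qquad r\ge0,
\]
is non-increasing.

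\begin{proposition}\label{prop:entropy}
Fix $A\ge1$ and $L\ge0$. Let $P\subseteq\R^n$ be a polyhedron with $h\le h_i\le Ah$ for all $i$, and let $\chi\colon[0,\infty)\to[0,1]$ be $L$-Lipschitz. Then
\[
\sum_i\frac1{h_i}\int_{P_i}\chi(\|x\|)\varphi_n(x)\de x\le\E\bigl[\chi(\|G\|)\,\Ent(\pi(\|G\|))\bigr]+o(1)
\]
as $h\to\infty$, uniformly in $n$, $P$ and $\chi$.
\end{proposition}

\begin{proof}
Denote the left-hand side by $\Sigma$. By Lemma \ref{lem:naz} (a), $\Sigma\le\sum_iw_i/h_i\le2$ for $h\ge1$. Fix $\eps\in(0,1/2)$ and set
\[
\rho:=\eps/h,\qquad T:=(\eps h)^{-2},\qquad\eta:=\eps^7.
\]
Below, $o(1)$ refers to $h\to\infty$ with $\eps$, $A$ and $L$ fixed.

Let $f:=(1-d/\rho)_+$ and $f_t(z):=\E f(z+\sqrt t\,G)$. Note that $\nabla f=-\rho^{-1}\ind_{\{d<\rho\}}\nabla d$ almost everywhere. Let $B$ be a standard Brownian motion in $\R^n$, and put
\[
X:=B_1,\qquad Z_t:=B_{1-t},\qquad R:=\|Z_T\|/\sqrt{1-T}.
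\]
Then $R$ has the law of $\|G\|$, and $\E(R-\|X\|)^2\le2T$ by \eqref{eq:hermite}. The process $f_{1-u}(B_u)$, $0\le u<1$, is a positive martingale bounded by $1$. Since $\Ent\ge0$ and $\Ent''(p)=-1/p$, It\^o's formula, applied conditionally on $Z_T$, gives
\begin{equation}\label{eq:ito}
\mathcal I:=\frac12\int_0^T\E\Bigl[\chi(R)\frac{\|\nabla f_t(Z_t)\|^2}{f_t(Z_t)}\Bigr]\de t\le\E\bigl[\chi(R)\,\Ent(f_T(Z_T))\bigr].
\end{equation}

\emph{Step 1: comparison with a halfspace.} Let $u$ be a unit vector, and suppose that $f$ vanishes on $\{x:\langle x,u\rangle\ge k\}$. We claim that
\begin{equation}\label{eq:line}
-\langle\nabla f_t(z),u\rangle\ge\frac{f_t(z)}{\sqrt t}\,\lambda\Bigl(\frac{k-\langle z,u\rangle}{\sqrt t}\Bigr)-\E\langle\nabla f(z+\sqrt t\,G),u\rangle_+.
\end{equation}
Let $\psi(r)$ be the restriction of $f$ to a line parallel to $u$, parametrized by $r=\langle x,u\rangle$. Put $F(r):=\Phi((r-\langle z,u\rangle)/\sqrt t)$ and $\mu:=F'(k)/F(k)$. Since $\lambda$ decreases, $F'\ge\mu F$ on $(-\infty,k]$. Therefore
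\[
\int(\psi')_-F'\ge\mu\int(\psi')_-F\ge-\mu\int\psi'F=\mu\int\psi F'.
\]
Subtracting $\int(\psi')_+F'$ and averaging over the lines gives \eqref{eq:line}.

\emph{Step 2: removal of the obtuse angles.} Since $\nabla f_t(Z_t)=\E[\nabla f(X)\mid Z_t]$,
\[
\|\nabla f_t(Z_t)\|^2=\frac1\rho\,\E\bigl[-\langle\nabla f_t(Z_t),\nabla d(X)\rangle\ind_{\{0<d(X)<\rho\}}\bigm|Z_t\bigr].
\]
When $d(X)>0$, we may apply \eqref{eq:line} with $u=\nabla d(X)$ and $k=\langle X,u\rangle+\rho$. Define
\[
S_i:=P_i+(0,(1-\eps)\rho)u_i,\qquad S:=\bigcup_iS_i,\qquad Y_t:=\lambda\Bigl(\frac{\langle X-Z_t,\nabla d(X)\rangle+\rho}{\sqrt t}\Bigr),
\]
and let $X'$ be a conditionally independent copy of $X$ given $Z_t$. As $Y_t\ge0$, we obtain
\[
\|\nabla f_t(Z_t)\|^2\ge\frac{f_t(Z_t)}{\rho\sqrt t}\,\E[\ind_S(X)Y_t\mid Z_t]-\frac1{\rho^2}\,\E\bigl[\langle\nabla d(X),\nabla d(X')\rangle_-\ind_{\{d(X')<\rho\}}\bigm|Z_t\bigr].
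\]
The vectors $X,X'$ are $(1-t)$-correlated. By Lemma \ref{lem:positive}, the last conditional expectation has mean $o(1)$, uniformly in $t\le T$. We use the inequality on the event $\{f_t(Z_t)\ge\eta\}$ and discard the complement. Since $T/(\eta\rho^2)$ does not depend on $h$, and $X$ is independent of $R$ given $Z_t$, this yields
\begin{equation}\label{eq:mainterm}
\mathcal I\ge\int_0^T\E\bigl[\chi(R)\ind_{\{f_t(Z_t)\ge\eta\}}\ind_S(X)Y_t\bigr]\frac{\mathrm dt}{2\rho\sqrt t}-o(1).
\end{equation}

\emph{Step 3: the main term.} Given $X$, the vector $X-Z_t$ is Gaussian with mean $tX$ and covariance $t(1-t)$ times the identity. So, given $X\in S_i$, the variable $Y_t$ has the law of
\[
\lambda\bigl(\sqrt t\,\langle X,u_i\rangle+\rho/\sqrt t+\sqrt{1-t}\,\xi\bigr).
\]
In particular $\E[\ind_S(X)Y_t^2]\le\E(1+|\xi|)^2\le4$. Moreover $f\ge\eps$ on $S$, so
\[
\mathbb P(X\in S,\ f_t(Z_t)<\eta)\le\eps^{-1}\E\bigl[f(X)\ind_{\{f_t(Z_t)<\eta\}}\bigr]\le\eps^6.
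\]
The measure $\mathrm dt/(2\rho\sqrt t)$ on $[0,T]$ has mass $\eps^{-2}$. By the Cauchy--Schwarz inequality, replacing $\chi(R)\ind_{\{f_t(Z_t)\ge\eta\}}$ by $\chi(\|X\|)$ in \eqref{eq:mainterm} therefore costs at most $2\eps+o(1)$.

For $X\in S_i$, the substitution $v=h_i\sqrt t$ and the properties of $\lambda$ give
\[
\int_0^T\E[Y_t\mid X]\frac{\mathrm dt}{2\sqrt t}\ge\frac{\kappa_\eps-o(1)}{h_i},\qquad\kappa_\eps:=\int_0^{1/\eps}\E\lambda\Bigl(v+\frac{A\eps}v+\xi\Bigr)\de v.
\]
Finally, for $y\in P_i$ and $0<r<\rho$ we have $\varphi_n(y+ru_i)\ge e^{-A\eps-\rho^2}\varphi_n(y)$ and $\chi(\|y+ru_i\|)\ge\chi(\|y\|)-L\rho$. Integrating over the disjoint sets $S_i$, we arrive at
\begin{equation}\label{eq:lower}
\mathcal I\ge(1-\eps)e^{-A\eps}\kappa_\eps\,\Sigma-2\eps-o(1).
\end{equation}
By \eqref{eq:one} and monotone convergence, $\kappa_\eps\to1$ as $\eps\to0$.

\emph{Step 4: the right-hand side of \eqref{eq:ito}.} By Jensen's inequality, it is at most $\E[\chi(R)\Ent(\E[f(X)\mid R])]$. Increasing all the $h_i$ by $\rho$ and using Lemma \ref{lem:naz} (a), we see that
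\[
\E|f(X)-\ind_P(X)|\le\rho(1+Ah+\rho)=A\eps+o(1).
\]
Rotational invariance gives $\E[\ind_P(X)\mid R]=\E[\pi(\|X\|)\mid R]$. Also $\E|\pi(\|X\|)-\pi(R)|=o(1)$, because $\pi$ is monotone with values in $[0,1]$, the density of $R$ is at most $1$, and $\E(R-\|X\|)^2\le2T$. Hence
\[
\E\bigl|\E[f(X)\mid R]-\pi(R)\bigr|\le A\eps+o(1).
\]
Since $\Ent$ is uniformly continuous, the proposition follows from \eqref{eq:ito} and \eqref{eq:lower} by letting first $h\to\infty$ and then $\eps\to0$.
\end{proof}

\subsection{Proofs regarding polyhedra with few facets}

\noindent\textbf{Proof of the upper bound in Theorem \ref{thm:facets} (a):} Let $P$ have at most $N$ constraints, put $h:=\sqrt{2\log N}$, and fix $\eps\in(0,1)$. The facets with $h_i>h$ contribute at most $N\varphi(h)\le1$ to $\per(P)$. Those with $h_i<\eps h$ contribute at most $1+\eps h$, by Lemma \ref{lem:naz} (a). Delete both groups and apply Proposition \ref{prop:entropy} with $\chi\equiv1$. Since $\Ent\le1/e$, we get
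\[
\per(P)\le2+\eps h+(e^{-1}+o(1))h,
\]
uniformly in $n$ and $P$. \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{cor:max}:} Write the variables as $\mu_i+\tau_i\langle G,u_i\rangle$ with $\tau_i\ge1$. Their maximum is at most $t$ precisely when $\langle G,u_i\rangle\le(t-\mu_i)/\tau_i$ for all $i$. Increasing $t$ by $\delta$ moves each of these hyperplanes by at most $\delta$, and so increases the probability by at most $\delta\sup_n\Gamma_{N,n}$. For independent standard normal variables the density is $N\varphi(t)\Phi(t)^{N-1}$, which is asymptotic to $e^{-1}\sqrt{2\log N}$ when $\Phi(t)=1-1/N$. \qed

\subsection{Proofs regarding general convex sets}

Let $P\subseteq\R^n$ be a polyhedron, put $a_i:=h_i^2/\sqrt{2n}$, and fix $A>1$. Delete first the constraints with $h_i<(2n)^{1/4}A^{-1/2}$, and then those with $h_i>(2n)^{1/4}A^{1/2}$. By the two parts of Lemma \ref{lem:naz}, the perimeter decreases by at most $1+2(2n)^{1/4}A^{-1/2}$. Since $A$ is arbitrary, the upper bound in Theorem \ref{thm:main} will follow once we show that
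\begin{equation}\label{eq:goal}
\limsup_{n\to\infty}\,(2n)^{-1/4}\per(P)\le J_*
\end{equation}
for every sequence $P=P^{(n)}$ with $h_i>0$ and $A^{-1}\le a_i\le A$ for all $i$. We fix such a sequence and pass to a subsequence along which the upper limit is a limit.

We embed $P$ in the two-parameter family
\[
P(s,r):=\Bigl\{x:\langle x,u_i\rangle\le h_i-\frac{a_is+r}{h_i}\text{ for all }i\Bigr\}.
\]
The parameter $s$ acts by dilation. Indeed, for $\kappa>0$,
\begin{equation}\label{eq:dilate}
\kappa P(s,r)=P(s',\kappa r),\qquad\text{where}\quad1-\frac{s'}{\sqrt{2n}}=\kappa\Bigl(1-\frac s{\sqrt{2n}}\Bigr).
\end{equation}
We measure these sets in the ball $D:=\sqrt nB_2^n$. Its uniform measure lies in so thin a shell that it can replace the sphere, and it has the advantage of being log-concave. Let
\[
q_n(s,r):=\frac{V_n(P(s,r)\cap D)}{V_n(D)},\qquad v_i(s,r):=\frac{V_{n-1}(P(s,r)_i\cap D)}{V_n(D)}.
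\]
The set of triples $(x,s,r)$ with $x\in P(s,r)\cap D$ is convex, so $q_n$ is log-concave by the Brunn--Minkowski inequality. Wherever $P(s,r)$ has non-empty interior,
\begin{equation}\label{eq:partials}
-\partial_sq_n=\sum_i\frac{a_iv_i}{h_i},\qquad-\partial_rq_n=\sum_i\frac{v_i}{h_i}.
\end{equation}

\begin{lemma}\label{lem:limit}
Along a subsequence, $q_n$ is uniformly Lipschitz on compact sets and converges locally uniformly to a function $q$. Either $q$ is constant, or $\Lambda:=-\log q$ is finite, positive, convex and non-decreasing in each variable, and satisfies
\begin{equation}\label{eq:growth}
\Lambda(s,r+\tau)\le e^\tau\Lambda(s,r)\qquad\text{for all }\tau\ge0.
\end{equation}
\end{lemma}

\begin{proof}
Let $(s,r)$ range over a compact set and let $n$ be large. The disjoint prisms $(P(s,r)_i\cap D)+(0,1/h_i)u_i$ lie in $\sqrt{n+5}\,B_2^n$. Hence $\sum_iv_i/h_i\le e^{5/2}$. By \eqref{eq:partials} and the Arzel\`a--Ascoli theorem, we obtain the first assertion, with $q$ Lipschitz and log-concave.

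Let $\tilde q_n(s,r):=\sigma(\{\theta:\sqrt n\,\theta\in P(s,r)\})$. Take $\kappa=1-n^{-3/4}$ in \eqref{eq:dilate}, so that $s'=s+o(1)$. Since $P(s,r)$ contains the origin and $V_n(\kappa D)/V_n(D)=\kappa^n\to0$,
\[
q_n(s',\kappa r)-\kappa^n\le\tilde q_n(s,r)\le q_n(s,r).
\]
So $\tilde q_n\to q$ locally uniformly. By \eqref{eq:dilate} again, the survival profile $\pi_r$ of $P(0,r)$ satisfies
\[
\pi_r(\sqrt n+s/\sqrt2)\to q(s,r)\qquad\text{locally uniformly in }(s,r).
\]

Let $\zeta\colon\R\to[0,1]$ be Lipschitz with compact support, and put $\chi(x):=\zeta(\sqrt2(x-\sqrt n))$. Then
\[
-\frac{\mathrm d}{\mathrm dr}\E\bigl[\chi(\|G\|)\pi_r(\|G\|)\bigr]=\sum_i\frac1{h_i}\int_{P(0,r)_i}\chi(\|x\|)\varphi_n(x)\de x.
\]
The hyperplanes defining $P(0,r)$ are at distances $(1+o(1))h_i$ from the origin. Apply Proposition \ref{prop:entropy} to $P(0,r)$ and integrate over $r\in[r_1,r_2]$. Since $\sqrt2(\|G\|-\sqrt n)$ converges in law to $\xi$, we obtain
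\[
\E\bigl[\zeta(\xi)(q(\xi,r_1)-q(\xi,r_2))\bigr]\le\E\Bigl[\zeta(\xi)\int_{r_1}^{r_2}\Ent(q(\xi,r))\de r\Bigr].
\]
As $\zeta$ is arbitrary and $q$ is continuous, $-\partial_rq\le\Ent(q)$ for every $s$ and almost every $r$.

Thus $\log\log(1/q)$ is non-decreasing and $1$-Lipschitz in $r$ wherever $0<q<1$. It follows that $q(s,\cdot)$ is identically $0$, or identically $1$, or takes all its values in $(0,1)$. The same alternative holds for all $s$, because $q(s+\tau,r)$ lies between $q(s,r+A\tau)$ and $q(s,r+\tau/A)$ for every $\tau\in\R$. In the third case we get \eqref{eq:growth}.
\end{proof}

\noindent\textbf{Proof of the upper bound in Theorem \ref{thm:main}:} We prove \eqref{eq:goal} along the subsequence of Lemma \ref{lem:limit}. Let $R^2$ be a chi-squared variable with $n+2$ degrees of freedom. Then
\[
\varphi_n(x)=\E\bigl[\ind_{\{\|x\|\le R\}}/V_n(RB_2^n)\bigr].
\]
Integrate this over $\partial P$, rescale $RB_2^n$ to $D$, and substitute $R=\sqrt n/(1-s/\sqrt{2n})$. By \eqref{eq:dilate}, the result is
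\[
\per(P)=\int_{-\infty}^{\sqrt{2n}}\psi_n(s)\sum_iv_i(s,0)\de s,
\]
where $\psi_n(s)$ is $R/\sqrt{2n}$ times the density of $R$ at the corresponding point. By Stirling's formula, $\psi_n\to\varphi$ locally uniformly. The convergence is uniform, since $\psi_n$ is unimodal.

By \eqref{eq:partials} and the Cauchy--Schwarz inequality,
\[
(2n)^{-1/4}\sum_iv_i=\sum_i\frac{\sqrt{a_i}\,v_i}{h_i}\le\sqrt{\partial_sq_n\,\partial_rq_n}\le\sqrt A\,|\partial_sq_n|.
\]
Since $\int|\partial_sq_n(s,0)|\de s\le1$, it follows that for every $M>0$,
\begin{equation}\label{eq:cs}
(2n)^{-1/4}\per(P)\le\int_{-M}^M\varphi(s)\sqrt{\partial_sq_n\,\partial_rq_n}\,(s,0)\de s+\sqrt A\,\varphi(M)+o(1).
\end{equation}
If $q$ is constant, the integral is at most $\sqrt A\,(q_n(-M,0)-q_n(M,0))\to0$, and we are done.

Otherwise, put $y(s):=\log\Lambda(s,0)$. Fix a point $s$ at which $y$ is differentiable, and let $(\alpha,\beta)$ be a limit point of the gradients of $-\log q_n$ at $(s,0)$. It is a subgradient of $\Lambda$ at $(s,0)$, so $\alpha=\Lambda(s,0)y'(s)$. Moreover $\alpha/A\le\beta\le A\alpha$ by \eqref{eq:partials}. Suppose that $\alpha>0$. For $s'<s$ and $\tau:=(s-s')\alpha/\beta$, convexity and \eqref{eq:growth} give
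\[
\Lambda(s,0)=\Lambda(s,0)+\alpha(s'-s)+\beta\tau\le\Lambda(s',\tau)\le e^\tau\Lambda(s',0).
\]
In other words, $y(s)-y(s')\le(s-s')\alpha/\beta$. Therefore
\[
\frac\beta\alpha\le b(s):=\min\Bigl\{A,\ \inf_{s'<s}\frac{s-s'}{y(s)-y(s')}\Bigr\}.
\]
Since $q(s,0)\alpha=g(y(s))y'(s)$, we conclude that
\[
\limsup_{n\to\infty}\sqrt{\partial_sq_n\,\partial_rq_n}\,(s,0)\le g(y(s))\,y'(s)\sqrt{b(s)},
\]
where the right-hand side is read as $0$ if $y'(s)=0$.

The integrands in \eqref{eq:cs} are uniformly bounded, so the reverse Fatou lemma applies. Because $\Lambda(\cdot,0)$ is convex and non-decreasing, the locally Lipschitz function $y$ is constant on a left half-line, possibly empty, and strictly increasing after it. On the part of $[-M,M]$ where it increases, we take $y$ as the variable of integration. By the definition of $b$, the inverse function $s(y)$ and $b(s(y))$ satisfy the hypothesis of Lemma \ref{lem:chords}. Hence the upper limit of the integral in \eqref{eq:cs} is at most $J_*$. Letting $M\to\infty$ proves \eqref{eq:goal}. \qed

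\section{Polyhedra cut out by random halfspaces}\label{sec:random}

It remains to evaluate the perimeter of $H_{N,n}$ in the critical window. The computation goes back to \cite{Naz}, see also \cite{IX}, and we include it for completeness. As in \cite{BCGTT}, it rests on the tail of the one-dimensional marginal,
\[
\mathrm F(t):=\mathbb P(\langle U_1,e_1\rangle>t)=\alpha_n\int_t^1(1-x^2)^{\frac{n-3}2}\de x,\qquad\alpha_n\sim\sqrt{\frac n{2\pi}}.
\]
Integration by parts gives
\[
0\le\frac{\alpha_n(1-t^2)^{\frac{n-1}2}}{(n-1)t}-\mathrm F(t)\le\frac{\mathrm F(t)}{(n-1)t^2},\qquad0<t<1,
\]
and therefore
\begin{equation}\label{eq:tail}
\mathrm F(t)\sim\frac{(1-t^2)^{\frac{n-1}2}}{t\sqrt{2\pi n}}\qquad\text{if }nt^2\to\infty.
\end{equation}

\begin{proposition}\label{prop:random}
Let $a\ge0$ and $m\in\R$. Suppose that $h=h(n)\to\infty$ and $N=N(n)$ satisfy
\[
\frac{h^2}{\sqrt{2n}}\to a,\qquad\frac{N\varphi(h)}h\to e^{m+a^2/2}.
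\]
Then $h^{-1}\E\per(H_{N,n})\to\E\,g(m+a\xi)$.
\end{proposition}

\begin{proof}
A point $x$ of the first hyperplane lies in the other halfspaces with probability $(1-\mathrm F(h/\|x\|))^{N-1}$. Hence
\[
\E\per(H_{N,n})=N\varphi(h)\,\E(1-\mathrm F(h/R))^{N-1},
\]
where $R^2-h^2$ is chi-squared with $n-1$ degrees of freedom. The variable $\theta:=(R^2-n)/\sqrt{2n}$ converges in law to $\xi+a$. For $t=h/R$, uniformly for bounded $\theta$,
\[
nt^2=h^2-2a\theta+o(1),\qquad nt^4=2a^2+o(1),\qquad nt^6=o(1).
\]
So \eqref{eq:tail} yields $N\mathrm F(h/R)=e^{m+a\theta}+o(1)$. By bounded convergence and a shift of the Gaussian variable,
\[
h^{-1}\E\per(H_{N,n})\to e^{m+a^2/2}\,\E\exp\bigl(-e^{m+a(\xi+a)}\bigr)=\E\,g(m+a\xi).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

The upper bound was proved in Section \ref{sec:upper}. Given $a>0$ and $m\in\R$, take $h=(2n)^{1/4}\sqrt a$ and $N=\lceil e^{m+a^2/2}h/\varphi(h)\rceil$. Proposition \ref{prop:random} gives
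\[
\liminf_{n\to\infty}n^{-1/4}\Gamma_n\ge2^{1/4}\sqrt a\;\E\,g(m+a\xi).
\]
Taking the supremum over $a$ and $m$ completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:facets}}

The polyhedra just constructed have $\exp(O(\sqrt n))$ facets. Together with Theorem \ref{thm:main}, this settles the second case of (b).

If $\log N\ll\sqrt n$, define $h>0$ by $N\varphi(h)=h$. Then $h\sim\sqrt{2\log N}$, and Proposition \ref{prop:random} applies with $a=m=0$. As $g(0)=1/e$, we obtain $\Gamma_{N,n}\ge(e^{-1}-o(1))\sqrt{2\log N}$. This matches the upper bound of Section \ref{sec:upper} and proves the first case of (b). The choice $N=n$ gives the lower bound in (a). \qed

\end{document}
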